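\documentclass[10pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Corollary}[subsection]{Corollary}
\newtheorem{Remark}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pf}{\noindent\textbf{Proof. }}
\newcommand{\fine}{$\blacktriangle$\par\medskip}

\begin{document}

\title{\textbf{Picard and Liouville theorems\\ for harmonic gradients of index one\\ in every dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study harmonic functions in dimension $n\ge3$ whose Hessian is nondegenerate and has exactly one negative eigenvalue. Without any growth assumption, we prove that an isolated singularity of such a function is removable or a simple pole, and that the growth at infinity is at most quadratic. On the complement of a finite set, the only examples are quadratic polynomials and multiples of a fundamental solution plus an affine function. In particular, we determine for which signatures an entire harmonic function with nondegenerate Hessian must be quadratic. This extends to all dimensions, and to functions with singularities, a Liouville theorem recently obtained in $\R^3$.
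\end{abstract}

\section{Introduction}

Gradients of harmonic functions are a classical substitute in $\R^n$ for holomorphic functions. A basic question is how much freedom such a map retains when it is required to be a local diffeomorphism, that is, when
\begin{equation}\label{problem}
\Delta h=0,\qquad \det D^2h\neq0 .
\end{equation}
In the plane a great deal is left: $\operatorname{Re}e^z$ solves \eqref{problem} on $\mathbb C$, and $\operatorname{Re}e^{1/z}$ solves it near an essential singularity.

In higher dimensions the local theory goes back to Lewy \cite{Le}, who proved that a locally injective harmonic gradient in $\R^3$ satisfies \eqref{problem}. Gleason and Wolff \cite{GW} found that the property behind his result is the presence of a single negative eigenvalue, and extended the theory to $\R^n$ under this condition. Global results are recent. Kalaj and Zhu \cite{KZ} showed that entire harmonic quasiregular maps of $\R^3$ are affine. The closest work to ours is \cite{L3}, where it is proved that a solution of \eqref{problem} on the whole of $\R^3$ is a quadratic polynomial.

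This leaves two natural problems: to decide what happens for $n\ge4$, and to describe the singularities that \eqref{problem} allows. In this paper we solve the Liouville problem for \eqref{problem} in every dimension and signature. In the signatures where rigidity holds, we derive it from a stronger local statement in the spirit of the big Picard theorem.

\subsection{The setting}
Unless otherwise stated, $n\ge3$. We write $B_r(x)$ for the open ball of center $x$ and radius $r$, and $B_r=B_r(0)$. A harmonic function $h$ on a domain of $\R^n$ is called \textbf{Lorentzian} if at each point $D^2h$ has one negative and $n-1$ positive eigenvalues. For $n=3$, condition \eqref{problem} says precisely that $h$ or $-h$ is Lorentzian.

Let $-\rho$ be the negative eigenvalue. It is simple, hence smooth. Since $\Delta h=0$, $\rho$ is the sum of the positive eigenvalues, so it is also the operator norm of $D^2h$. We set
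$$
\sigma=\log\rho,\qquad J=-\det D^2h,\qquad w=\frac J{\rho^2},
$$
and we note that
\begin{equation}\label{basic}
\log J=2\sigma+\log w,\qquad \log w\le(n-2)\sigma .
\end{equation}
The proofs rest on the fact that $\log J$ and $w^{1/n}$ are both superharmonic. The first controls the spherical means of $\log J$ from above, and the second bounds $w$ from below by a radial function. Together they limit the growth of $\rho$.

\subsection{Isolated singularities: the two main results}
Our first theorem concerns a singularity at a finite point.

\begin{Theorem}\label{point}
Let $h$ be a Lorentzian harmonic function on $B_1\setminus\{0\}$. Then
$$
h(x)=-c|x|^{2-n}+h_0(x),
$$
where $c\ge0$ and $h_0$ is harmonic on $B_1$.
\end{Theorem}

This is the conclusion of B\^ocher's theorem, but no sign or growth condition is imposed on $h$. The second theorem deals with the point at infinity.

\begin{Theorem}\label{infinity}
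Let $h$ be a Lorentzian harmonic function on $\R^n\setminus\overline B_1$. Then there is a harmonic polynomial $P$ of degree at most two such that
$$
h(x)=P(x)+O(|x|^{2-n})\qquad\text{as } |x|\to\infty .
$$
\end{Theorem}

\subsection{Global consequences}
Combining the two theorems with a covering argument, we obtain a classification.

\begin{Theorem}\label{global}
Let $S\subset\R^n$ be finite, possibly empty, and let $h$ be a Lorentzian harmonic function on $\R^n\setminus S$. Then either $h$ is a quadratic polynomial, or
$$
h(x)=-c|x-x_0|^{2-n}+\ell(x),
$$
with $c>0$, $x_0\in S$ and $\ell$ affine.
\end{Theorem}

\begin{Corollary}\label{signature}
Let $p,q\ge1$ and $n=p+q\ge2$. The following are equivalent:
\begin{itemize}
\item[$(i)$] every solution of \eqref{problem} on $\R^n$ whose Hessian has signature $(p,q)$ is a quadratic polynomial;
\item[$(ii)$] $n\ge3$ and $\min\{p,q\}=1$.
\end{itemize}
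\end{Corollary}

For the last consequence we recall a theorem of Gleason and Wolff \cite{GW}: \emph{if the Hessian of a harmonic function has at most one negative eigenvalue at every point of a domain, then its determinant vanishes there either everywhere or nowhere}. It is used only in the next statement.

\begin{Corollary}\label{picard}
Let $h$ be harmonic on $B_1\setminus\{0\}$, with $\det D^2h\not\equiv0$. Suppose that there is no $c\in\R$ for which $h-c|x|^{2-n}$ extends harmonically to the origin. Then every neighborhood of the origin contains points where $D^2h$ has at least two negative eigenvalues, and points where it has at least two positive ones. For $n=3$, $\det D^2h$ changes sign in every such neighborhood.

The same conclusions hold near infinity if $h$ is harmonic on $\R^n\setminus\overline B_1$, $\det D^2h\not\equiv0$, and $h$ is not $O(|x|^2)$ at infinity.
\end{Corollary}

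\begin{Remark}
\emph{The case $n=3$, $S=\emptyset$ of Theorem \ref{global} is the main result of \cite{L3}. That paper also gives a trichotomy for entire harmonic functions on $\R^3$ according to the sign of $\det D^2h$, and we claim nothing new for entire functions of three variables. To our knowledge, the results above are new for $n\ge4$, and Theorem \ref{point} and the case $S\ne\emptyset$ of Theorem \ref{global} are new for $n=3$ as well. Our proofs do not use \cite{L3}.}
\end{Remark}

\section{Pointwise inequalities}

Let $h$ be a Lorentzian harmonic function, and let $A=D^2h$. We define
$$
Q=-\Delta\log J,\qquad E=-\Delta\log w=Q+2\Delta\sigma,\qquad
T=\frac{|A|^2I-2A^2}{\rho^2},
$$
where $|A|$ is the Hilbert--Schmidt norm. The numerator of $T$ is, up to a constant factor, the stress-energy tensor of the harmonic map $\nabla h$. It is divergence free, because $\sum_j\partial_j(A^2)_{ij}=\sum_{j,l}h_{ijl}h_{jl}=\frac12\partial_i|A|^2$. Hence
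\begin{equation}\label{divT}
\dv T=-2T\nabla\sigma,\qquad \tr T=(n-2)\frac{|A|^2}{\rho^2}\ge n-2 .
\end{equation}
We denote by $T^\sharp=(T^2)^{1/2}$ the absolute value of $T$, and we regard symmetric matrices as bilinear forms.

\begin{Proposition}\label{pointwise}
With $C$ depending only on $n$, we have
\begin{align}
&Q\ge0,\qquad |\nabla\sigma|^2\le C\big(Q+|\nabla\log J|^2\big), \tag{P1}\label{P1}\\
&|\nabla\log w|^2\le nE, \tag{P2}\label{P2}\\
&\Delta\sigma\ge-20E, \tag{P3}\label{P3}\\
&T^\sharp\le2I,\qquad T^\sharp(\nabla\sigma,\nabla\sigma)\le12E. \tag{P4}\label{P4}
\end{align}
In particular, $\log J$ and $w^{1/n}$ are superharmonic, $\sigma-20\log w$ is subharmonic, and $Q\le41E$.
\end{Proposition}

The superharmonicity of $\log J$ goes back to \cite{GW}. For $n=3$, \eqref{P2} is the counterpart, under the Legendre transform, of the Jacobi inequality of Warren and Yuan \cite{WY}.

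\medskip
\pf Fix a point. The inequalities are unchanged if $h$ is multiplied by a positive constant, so we may assume that $\rho=1$ there. Choose orthonormal coordinates $x_0,\dots,x_{n-1}$ in which $A$ is diagonal at the point, with eigenvalues
$$
\kappa_0=-1,\qquad \kappa_1\ge\dots\ge\kappa_{n-1}>0,\qquad \sum_{i\ge1}\kappa_i=1 .
$$
Since $\Delta A=0$, the formulas for the derivatives of a determinant and of a simple eigenvalue give
\begin{equation}\label{QD}
Q=\sum_{i,j,k}\frac{h_{ijk}^2}{\kappa_i\kappa_j},\qquad
\Delta\sigma=2\sum_{j\ge1}\sum_k\frac{h_{0jk}^2}{1+\kappa_j}-\sum_kh_{00k}^2 .
\end{equation}
If $i,j,k$ are distinct, the total coefficient of $h_{ijk}^2$ in $\Delta\sigma$ is nonnegative, and in $Q$ it equals
$$
\frac{2(\kappa_i+\kappa_j+\kappa_k)}{\kappa_i\kappa_j\kappa_k}\ge0 .
$$
Indeed, when one of the indices is $0$, the numerator is nonpositive and the denominator is negative.

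The remaining third derivatives fall into $n$ disjoint groups, the $k$-th being $\{h_{iik}:0\le i\le n-1\}$. Let $Q_k$ and $D_k$ be the contributions of the $k$-th group to $Q$ and $\Delta\sigma$, and let $E_k=Q_k+2D_k$. Then
\begin{equation}\label{groups}
Q\ge\sum_kQ_k,\qquad \Delta\sigma\ge\sum_kD_k,\qquad E\ge\sum_kE_k .
\end{equation}
Fix $k$ and put $y_i=h_{iik}/\kappa_i$. From $\partial_k\Delta h=0$ and \eqref{QD} we get
\begin{equation}\label{y}
\partial_k\sigma=y_0=\sum_{i\ge1}\kappa_iy_i,\qquad
\partial_k\log w=\sum_{i\ge1}(1-\kappa_i)y_i,
\end{equation}
\begin{equation}\label{Qk}
Q_k=\sum_{i\ge0}y_i^2+\frac2{\kappa_k}\sum_{i\ge0,\ i\ne k}\kappa_iy_i^2 .
\end{equation}

\medskip\noindent\emph{The group $k=0$.} Here the sums run over indices $\ge1$, unless a further restriction is shown. Since $(1-\kappa_i)^2\ge\sum_{j\ne i}\kappa_j^2$,
$$
Q_0=y_0^2+\sum_i(1-2\kappa_i)y_i^2
=\sum_i(1-\kappa_i)^2y_i^2+2\sum_{i<j}\kappa_i\kappa_jy_iy_j
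\ge\sum_{i<j}(\kappa_jy_i+\kappa_iy_j)^2 .
$$
The numbers $\kappa_jy_i+\kappa_iy_j$, $i<j$, add up to $\partial_0\log w$. Using \eqref{basic} we deduce
\begin{equation}\label{a0}
Q_0\ge0,\qquad (\partial_0\sigma)^2\le C\big(Q_0+(\partial_0\log J)^2\big).
\end{equation}
Next, set $V=\sum_i\kappa_i(y_i-y_0)^2=\sum_i\kappa_iy_i^2-y_0^2$. We compute
\begin{align}
D_0&=2\sum_i\frac{\kappa_i^2}{1+\kappa_i}y_i^2-y_0^2
=V-\sum_i\frac{\kappa_i(1-\kappa_i)}{1+\kappa_i}y_i^2,\label{D0}\\
E_0&=V+\sum_i\frac{(1-\kappa_i)^2}{1+\kappa_i}y_i^2 .\label{E0}
\end{align}
As $\sum_i(1+\kappa_i)=n$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{b0}
(\partial_0\log w)^2\le nE_0 .
\end{equation}
For $i\ge2$ we have $\kappa_i\le1/2$, so $E_0\ge V+\frac16\sum_{i\ge2}y_i^2$. Let $\delta=1-\kappa_1=\sum_{i\ge2}\kappa_i$. Then
\begin{equation}\label{d0}
\delta y_0^2\le2\sum_{i\ge2}\kappa_i\big((y_i-y_0)^2+y_i^2\big)\le2V+\sum_{i\ge2}y_i^2\le6E_0 .
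\end{equation}
Consequently $\kappa_1\delta y_1^2\le2V+2\delta y_0^2\le14E_0$, and \eqref{D0} gives
\begin{equation}\label{c0}
-D_0\le\kappa_1\delta y_1^2+\sum_{i\ge2}y_i^2\le20E_0 .
\end{equation}

\medskip\noindent\emph{The groups $k\ge1$.} Write $\kappa=\kappa_k$, and let $\sum'$ denote summation over $i\ge1$, $i\ne k$. This range is not empty because $n\ge3$. Put
$$
p_i=\frac{\kappa_i}{1-\kappa},\qquad m={\sum}'p_iy_i,\qquad d=y_k-m,\qquad f=(1-\kappa)d .
$$
Thus $\sum'p_i=1$, $y_0=m+\kappa d$, and $\partial_k\log w=\sum'y_i+f$. By \eqref{QD},
\begin{equation}\label{ck}
D_k=\frac{1-\kappa}{1+\kappa}y_0^2\ge0 .
\end{equation}
From $m^2\le\sum'p_iy_i^2$ we obtain
$$
\sum_{i\ge0,\ i\ne k}\kappa_iy_i^2\ge(1-\kappa)m^2-y_0^2=-\kappa(m^2+2md+\kappa d^2).
$$
Inserting this in \eqref{Qk},
\begin{equation}\label{Qlow}
Q_k\ge{\sum}'y_i^2-2mf+f^2\ge{\sum}'(1-p_i)y_i^2+(m-f)^2 .
\end{equation}
On the other hand $m=\kappa(m-f)+(1-\kappa)y_0$, and therefore
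$$
\partial_k\log J=2y_0+{\sum}'y_i+f=(4-2\kappa)y_0+{\sum}'(1-p_i)y_i+(2\kappa-1)(m-f).
$$
By \eqref{Qlow}, the last two terms are bounded in absolute value by $C\sqrt{Q_k}$. Hence
\begin{equation}\label{ak}
Q_k\ge0,\qquad(\partial_k\sigma)^2\le C\big(Q_k+(\partial_k\log J)^2\big).
\end{equation}
We now substitute $m=y_0-\kappa d$ in the first inequality of \eqref{Qlow} and add $2D_k$:
$$
E_k\ge{\sum}'y_i^2+\frac{1-\kappa}{1+\kappa}\Big[y_0^2+\big(y_0-(1+\kappa)d\big)^2\Big].
$$
The square bracket is at least $(1+\kappa)^2d^2/2$, so $E_k\ge\sum'y_i^2+f^2/2$. The sum has $n-2$ terms. By the Cauchy--Schwarz inequality and the last display,
\begin{equation}\label{bk}
(\partial_k\log w)^2\le nE_k,\qquad(1-\kappa_k)(\partial_k\sigma)^2\le2E_k .
\end{equation}

\medskip\noindent\emph{Conclusion.} We sum over $k$ and use \eqref{groups}. Then \eqref{P1} follows from \eqref{a0} and \eqref{ak}, \eqref{P2} from \eqref{b0} and \eqref{bk}, and \eqref{P3} from \eqref{c0} and \eqref{ck}. Finally, $T$ is diagonal with entries $t_k=1+\sum_{i\ge1}\kappa_i^2-2\kappa_k^2$, and
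$$
|t_0|\le1-\kappa_1^2\le2\delta,\qquad
0\le t_k\le1-\kappa_k^2+(1-\kappa_k)^2=2(1-\kappa_k)\quad(k\ge1).
$$
Thus \eqref{P4} follows from \eqref{d0} and \eqref{bk}. \fine

\section{Why a single negative eigenvalue?}\label{examples}

In this section we check that the hypotheses and the conclusions cannot be improved.

The Hessian of $-|x|^{2-n}$ has eigenvalues $(n-2)|x|^{-n}(1-n,1,\dots,1)$. Hence $-c|x|^{2-n}+h_0$ is Lorentzian near the origin for every $c>0$ and every harmonic $h_0$, and the pole in Theorem \ref{point} does occur. When $h_0=0$, $w^{1/n}$ is a multiple of $|x|^{2-n}$, so equality holds in \eqref{P2}. It is this sharp exponent that will rule out poles of higher order.

Now let $p,q\ge2$. On $\R^n=\mathbb C^2\times\R^{n-4}$, with coordinates $(z_1,z_2,t)$, consider
\begin{equation}\label{example}
h=\operatorname{Re}\big(z_1z_2+e^{z_1}\big)+\sum_{j=1}^{n-4}\varepsilon_j\Big(t_j^2-\frac{|z_1|^2}2\Big),\qquad\varepsilon_j=\pm1 .
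\end{equation}
This function is harmonic and is not a polynomial. Its Hessian is the direct sum of $\operatorname{diag}(2\varepsilon_j)$ and of a matrix
$$
\begin{pmatrix}*&M\\ M&0\end{pmatrix},\qquad M=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
$$
The latter is nondegenerate and has an isotropic plane, so its signature is $(2,2)$. A suitable choice of the $\varepsilon_j$ gives $D^2h$ signature $(p,q)$ everywhere.

\section{Growth estimates: the key result}

The aim of this section is to exclude essential singularities. We begin with the standard logarithmic Caccioppoli inequality for the positive superharmonic function $w^{1/n}$.

\begin{Lemma}\label{hardy}
If $h$ is a Lorentzian harmonic function on $\Omega$, then
$$
\int E\phi^2\le4n\int|\nabla\phi|^2\qquad\forall\,\phi\in C_c^\infty(\Omega).
$$
\end{Lemma}

\pf Integrating by parts and using \eqref{P2},
$$
\int E\phi^2=2\int\phi\,\langle\nabla\phi,\nabla\log w\rangle\le2\Big(n\int E\phi^2\Big)^{1/2}\Big(\int|\nabla\phi|^2\Big)^{1/2}.
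$$
The claim follows. \fine

In particular, the integrals of $E$, $Q$ and $|\nabla\log w|^2$ over a compact subset of $\Omega$ are bounded independently of $h$. The next lemma turns a bound on the mean of $\log J$ into a pointwise bound on the Hessian. We write $(u)_B$ for the mean of $u$ over $B$.

\begin{Lemma}\label{local}
Let $h$ be a Lorentzian harmonic function near the closure of $B=B_{4s}(x)$. Suppose that, for some $\Lambda\ge1$,
$$
\log w\ge-\Lambda\quad\text{on }B,\qquad(\log J)_B\le\Lambda .
$$
Then $\sigma(x)\le C\Lambda$, where $C$ depends only on $n$.
\end{Lemma}

\pf By \eqref{basic}, $\sigma+\Lambda\ge0$ on $B$ and $(\sigma+\Lambda)_B\le2\Lambda$. The subharmonic function $\sigma-20\log w$ does not exceed $(\sigma+\Lambda)+19\Lambda$, so the mean value inequality gives
\begin{equation}\label{rhow}
\rho\le e^{C\Lambda}w^{20}\qquad\text{on }B_s(x).
\end{equation}
There is also a point $x'\in B_s(x)$ with $\sigma(x')\le C\Lambda$, and hence $w(x')\le e^{C\Lambda}$. Since $w^{1/n}$ is positive and superharmonic, and $B_s(x)\subset B_{2s}(x')\subset B$,
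$$
(w^{1/n})_{B_s(x)}\le2^nw(x')^{1/n}\le e^{C\Lambda}.
$$
Together with \eqref{rhow}, this yields $(\rho^p)_{B_s(x)}\le e^{C\Lambda}$ for $p=1/(20n)$. By \cite[Section 9, Lemma 2]{FS}, every harmonic function $u$ satisfies
$$
|u(x)|^p\le C(n,p)\,(|u|^p)_{B_s(x)}\qquad\forall\,p>0 .
$$
We conclude by applying this to the entries of $D^2h$. \fine

From now on constants may depend on $h$, and $j(r)$ denotes the mean of $\log J$ over $\partial B_r$. Since $Q\ge0$,
\begin{equation}\label{ode}
\big(r^{n-1}j'(r)\big)'\le0 .
\end{equation}

\begin{Theorem}\label{growth}
Let $h$ be a Lorentzian harmonic function.
\begin{itemize}
\item[$(i)$] If $h$ is defined on $\R^n\setminus\overline B_1$, then $j(r)$ is bounded above for $r\ge2$, and $\rho(x)\le|x|^C$ for large $|x|$.
\item[$(ii)$] If $h$ is defined on $B_1\setminus\{0\}$, then $\rho(x)\le|x|^{-C}$ for small $|x|$.
\end{itemize}
\end{Theorem}

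\pf $(i)$ By \eqref{ode}, $j'(r)\le Cr^{1-n}$ for $r\ge2$. Since $n\ge3$, $j$ is bounded above. The minimum principle gives $w^{1/n}\ge c|x|^{2-n}$ for $|x|\ge2$, with $c>0$. By \eqref{basic}, both $\log w$ and $\log J$ are then at least $-C\log|x|$ there.

The function $\log J+C\log|x|$ is thus nonnegative, with spherical means $O(\log r)$. Its mean over $B_{|x|/2}(x)$ is therefore $O(\log|x|)$. Lemma \ref{local} applies to this ball, with $\Lambda$ a fixed multiple of $\log|x|$.

\medskip
$(ii)$ Comparing $w^{1/n}$ with $\min_{\partial B_{1/2}}w^{1/n}-\varepsilon|x|^{2-n}$ and letting $\varepsilon\to0$, we see that $\log w$ is bounded below on $B_{1/2}\setminus\{0\}$. By \eqref{basic} so is $\log J$, which therefore extends superharmonically across the origin. By the Riesz decomposition theorem (see \cite{AG}), $Q\in L^1(B_{1/2})$ and
\begin{equation}\label{riesz}
\log J(x)=a|x|^{2-n}+c_n\int_{B_{1/2}}\frac{Q(y)}{|x-y|^{n-2}}\,dy+g(x),
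\end{equation}
with $a\ge0$ and $g$ harmonic on $B_{1/2}$. The main point is to prove that $a=0$.

Suppose that $a>0$. For small $r$ consider $h_r(x)=r^{-2}h(rx)$, and mark the associated quantities with the subscript $r$. Thus $\sigma_r(x)=\sigma(rx)$, and similarly for $J_r$ and $w_r$. Let $U=\{1<|x|<2\}$. By Lemma \ref{hardy}, \eqref{P2} and \eqref{P4},
\begin{equation}\label{uniform}
\int_U|\nabla\log w_r|^2+\int_UT_r^\sharp(\nabla\sigma_r,\nabla\sigma_r)\le C
\end{equation}
uniformly in $r$. From \eqref{riesz},
$$
r^{n-2}\log J_r(x)=a|x|^{2-n}+c_n\int_{B_{1/2}}\frac{Q(y)}{|x-y/r|^{n-2}}\,dy+r^{n-2}g(rx).
$$
The gradient of the integral term has norm in $L^1(U)$ at most
$$
C\int_{B_{1/2}}\min\Big\{1,\frac{r^{n-1}}{|y|^{n-1}}\Big\}Q(y)\,dy,
$$
which tends to zero by dominated convergence. Using \eqref{basic} and \eqref{uniform}, we find that the fields $\xi_r=r^{n-2}\nabla\sigma_r$ satisfy
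$$
\xi_r\to-\frac{a(n-2)}2\,\frac x{|x|^n},\qquad T_r^\sharp(\xi_r,\xi_r)\to0\qquad\text{in }L^1(U).
$$
Along a sequence $r\to0$ both limits hold almost everywhere. Since $a>0$ and $0\le T_r^\sharp\le2I$, along this sequence
\begin{equation}\label{radial}
\int_UT_r^\sharp(x,x)\to0 .
\end{equation}
Now fix $0\le\phi\in C_c^\infty(U)$, $\phi\not\equiv0$. Integrating $\dv(\phi\,T_rx)$ and using \eqref{divT},
$$
(n-2)\int\phi\le\int\phi\,\tr T_r=\int T_r\big(x,\,2\phi\nabla\sigma_r-\nabla\phi\big).
$$
For all vectors $\xi,\eta$ we have $T_r(\xi,\eta)^2\le T_r^\sharp(\xi,\xi)\,T_r^\sharp(\eta,\eta)$. Hence the right hand side tends to zero, by \eqref{uniform} and \eqref{radial}. This contradiction shows that $a=0$.

By Lemma \ref{hardy} and $Q\le41E$, the integral of $Q$ over $B_r\setminus B_{r/2}$ is at most $Cr^{n-2}$ for $r\le1/4$. We sum over dyadic annuli and use \eqref{riesz} with $a=0$:
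$$
-|\partial B_1|\,r^{n-1}j'(r)=\int_{B_r}Q\le Cr^{n-2}.
$$
Thus $j(r)\le C\log(1/r)$ for small $r$. As $\log w$ and $\log J$ are bounded below, Lemma \ref{local} applies to $B_{|x|/2}(x)$, with $\Lambda$ a fixed multiple of $\log(1/|x|)$. \fine

\section{Classification results}

We now prove the statements in the Introduction. A harmonic function on $B_1\setminus\{0\}$ or on $\R^n\setminus\overline B_1$ has a Laurent expansion
\begin{equation}\label{laurent}
h(x)=\sum_{d\ge0}P_d(x)+\sum_{l\ge0}|x|^{2-n-2l}\,Y_l(x),
\end{equation}
where $P_d$ and $Y_l$ are homogeneous harmonic polynomials of degrees $d$ and $l$. The series converge absolutely and locally uniformly, together with all their derivatives; see \cite[Chapter 10]{ABR}. By Theorem \ref{growth}, in the punctured ball only finitely many $Y_l$ are nonzero, and in the exterior domain only finitely many $P_d$ are nonzero. It remains to examine the leading term. When its Hessian is degenerate, we shall appeal to Lemma \ref{homogeneous} in the Appendix.

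\subsection{Poles: proof of Theorem \ref{point}}
If all the $Y_l$ vanish there is nothing to prove. Otherwise let $l$ be the largest index with $Y_l\ne0$, and let $H=|x|^{2-n-2l}Y_l$. Then
$$
r^{n+l}D^2h(rx)\to D^2H(x)\qquad\text{as }r\to0,
$$
uniformly on $\partial B_1$. The degree of $H$ is negative, so $\det D^2H\not\equiv0$ by Lemma \ref{homogeneous} $(i)$. Hence $w(x)\ge c|x|^{-(n-2)(n+l)}$ for small $x$ in some open cone, with $c>0$. The mean $\mu(r)$ of $w^{1/n}$ over $\partial B_r$ therefore satisfies
$$
\mu(r)\ge c'\,r^{-(n-2)(1+l/n)},\qquad c'>0 .
$$
On the other hand $(r^{n-1}\mu')'\le0$, so $\mu(r)\le Cr^{2-n}$ for small $r$. It follows that $l=0$, that is, $H$ is a multiple of $|x|^{2-n}$. The multiple is negative, since otherwise $D^2h$ would have $n-1\ge2$ negative eigenvalues near the origin. \fine

\subsection{The point at infinity: proof of Theorem \ref{infinity}}
Suppose by contradiction that the largest index $d$ with $P_d\ne0$ is at least $3$. As $R\to\infty$,
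\begin{equation}\label{blowdown}
R^{2-d}D^2h(Rx)\to D^2P_d(x)
\end{equation}
locally uniformly on $\R^n\setminus\{0\}$. Hence $D^2P_d$ has at most one negative eigenvalue at each point.

By \eqref{laurent}, for large $|x|$ the function $J$ is a convergent series of homogeneous terms $J_i$ of integer degrees $i\le n(d-2)$, with $J_{n(d-2)}=-\det D^2P_d$. Let $m$ be the largest index with $J_m\not\equiv0$. Then
$$
F_R(x):=R^{-m}J(Rx)\to J_m(x)\ge0\qquad\text{in }C^2_{\mathrm{loc}}(\R^n\setminus\{0\}).
$$

We claim that $J_m>0$. Let $U=\{1/2<|x|<2\}$. By Lemma \ref{hardy}, the nonnegative functions $-\Delta\log F_R=R^2Q(R\,\cdot)$ are bounded in $L^1(U)$. Let $p_R\ge0$ be the Newtonian potentials of their restrictions to $U$; these are also bounded in $L^1(U)$. The functions $g_R=\log F_R-p_R$ are harmonic on $U$ and satisfy $g_R\le C$. They are bounded in $L^1$ on a small closed ball where $J_m>0$. Harnack's inequality for $C-g_R$ then gives $\log F_R\ge g_R\ge-C'$ on $\partial B_1$, which proves the claim.

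It follows that $\log F_R\to\log J_m$ in $C^2_{\mathrm{loc}}(\R^n\setminus\{0\})$. This has two consequences.

First, $j(R)=m\log R+O(1)$, so $m\le0$ by Theorem \ref{growth} $(i)$. Since $n(d-2)>0$, we get $\det D^2P_d\equiv0$. By Lemma \ref{homogeneous} $(ii)$, $D^2P_d$ vanishes at some point of $\partial B_1$.

Second, $Q+|\nabla\log J|^2=O(|x|^{-2})$, so $|\nabla\sigma|=O(|x|^{-1})$ by \eqref{P1}. Therefore
$$
\max_{\partial B_R}\rho\le C\min_{\partial B_R}\rho
$$
for large $R$. By \eqref{blowdown}, the operator norm of $D^2P_d$ satisfies the same inequality on $\partial B_1$. Its minimum there is zero, so $D^2P_d\equiv0$, a contradiction. \fine

\subsection{Finitely many singularities: proof of Theorem \ref{global}}
Discard the removable singularities, and let $x_1,\dots,x_N$ be the remaining ones. By Theorems \ref{point} and \ref{infinity} and the classical Liouville theorem,
$$
h(x)=P(x)-\sum_{i=1}^Nc_i|x-x_i|^{2-n},
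$$
where $c_i>0$ and $P$ is a harmonic polynomial of degree at most two. If $N=0$ we are done. Suppose that $N\ge1$, and let $M=D^2P$.

We first show that $M$ is zero or invertible. Otherwise, being trace free, $M$ has a unit eigenvector $e$ with negative eigenvalue, and a unit vector $v$ in its kernel. At the point $tv$, as $t\to\infty$,
$$
h_{ee}\to M(e,e)<0,\qquad h_{ev}=O(t^{-n}),\qquad t^nh_{vv}\to-(n-1)(n-2)\sum_ic_i<0 .
$$
For large $t$, $D^2h$ is then negative definite on the plane spanned by $e$ and $v$, which is impossible.

In both remaining cases, $F=\nabla h$ extends to a continuous map of $\mathbb S^n=\R^n\cup\{\infty\}$ into itself. It sends each $x_i$ to $\infty$, and $F(\infty)=\infty$ exactly when $M$ is invertible. Let $Z$ be the finite set $F(\{x_1,\dots,x_N,\infty\})$. Away from $x_1,\dots,x_N,\infty$ the map $F$ is a local diffeomorphism, so $F^{-1}(Z)$ is closed and countable. Its complement $X$ is therefore connected. The map $F:X\to\mathbb S^n\setminus Z$ is a proper local diffeomorphism, hence a covering. Since $n\ge3$ the target is simply connected, and $F$ is injective on $X$.

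For $y=x-x_i\to0$ we have
$$
\frac F{|F|^2}=\frac{|y|^{n-2}y}{(n-2)c_i}+o(|y|^{n-1}),
$$
so $F$ has nonzero local degree at $x_i$. Thus it maps every neighborhood of $x_i$ onto a neighborhood of $\infty$. If $M$ is invertible, the same holds at $\infty$, where $F(x)=Mx+O(1)$. By injectivity on $X$, only one point can be sent to $\infty$. Hence $N=1$ and $M=0$. \fine

\subsection{Signatures: proof of Corollaries \ref{signature} and \ref{picard}}
If $n\ge3$ and $\min\{p,q\}=1$, then $h$ or $-h$ is Lorentzian, and Theorem \ref{global} applies with $S=\emptyset$. In the other cases, $\operatorname{Re}e^z$ and \eqref{example} are counterexamples. This proves Corollary \ref{signature}.

As for Corollary \ref{picard}, suppose that $D^2h$ has at most one negative eigenvalue on some punctured ball about the origin. By analyticity its determinant does not vanish identically there, and by the theorem of Gleason and Wolff it has no zeros. Being trace free, $D^2h$ has then exactly one negative eigenvalue. After a dilation, Theorem \ref{point} contradicts the assumption on $h$. The same argument applies to $-h$. For $n=3$, a trace free symmetric matrix has positive determinant if two eigenvalues are negative, and negative determinant if two are positive. At infinity we use Theorem \ref{infinity} in place of Theorem \ref{point}. \fine

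\section{Appendix}

We prove the lemma on homogeneous functions used above. It relies on the classical fact that a gradient map of constant rank has affine fibers; see Hartman and Nirenberg \cite{HN}.

\begin{Lemma}\label{homogeneous}
Let $H\not\equiv0$ be harmonic on $\R^n\setminus\{0\}$ and homogeneous of degree $d$.
\begin{itemize}
\item[$(i)$] If $d<0$, then $\det D^2H\not\equiv0$.
\item[$(ii)$] Suppose that $H$ is a polynomial of degree $d\ge3$, that $\det D^2H\equiv0$, and that $D^2H$ has at most one negative eigenvalue at each point. Then $D^2H(v)=0$ for some $v\ne0$.
\end{itemize}
\end{Lemma}

\pf Assume that $\det D^2H\equiv0$. Take a small open set $O$ on which $D^2H$ has maximal rank, and a smooth nowhere vanishing field $v(x)\in\ker D^2H(x)$ on $O$. By the constant rank theorem we may suppose that $\nabla H(O)$ is a submanifold. The tangent space at $x$ to a fiber of $\nabla H$ is
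$$
\ker D^2H(x)=\big(\operatorname{Im}D^2H(x)\big)^\perp,
$$
that is, the normal space of this submanifold at $\nabla H(x)$. It is constant along the fiber, so the fibers are locally affine. Hence
\begin{equation}\label{line}
\nabla H\big(x+sv(x)\big)=\nabla H(x)
\end{equation}
for $x\in O$ and small $s$. By analyticity, \eqref{line} persists along the line until it meets the origin, and for all $s\in\R$ if $H$ is a polynomial.

$(i)$ At least one of the two half-lines issuing from $x$ avoids the origin, and $\nabla H\to0$ along it. Thus $\nabla H=0$ on $O$, which is impossible.

$(ii)$ Fix $x\in O$, and write $v=v(x)$, $L=Dv(x)$ and
$$
D^2H(x+sv)=\sum_{i=0}^NA_is^i,\qquad A_N\ne0 .
$$
The matrices $A_i$ are symmetric and trace free. Differentiating \eqref{line} in $x$ gives $D^2H(x+sv)(I+sL)=A_0$, that is,
$$
A_i=A_0(-L)^i\quad(0\le i\le N),\qquad A_0L^{N+1}=0 .
$$
Suppose that $N\ge1$. Since $A_0L=-A_1$ is symmetric, $L^tA_0=A_0L$, and so
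$$
(L^N)^tA_0L^N=A_0L^{2N}=0 .
$$
The image of $L^N$ is therefore isotropic for $A_0$. As $A_0$ has at most one negative eigenvalue, this image has dimension at most one modulo $\ker A_0$. Hence $A_N=\pm A_0L^N$ has rank at most one. A symmetric trace free matrix of rank at most one is zero, a contradiction.

Thus $N=0$. The coefficient of $s^{d-2}$ in $D^2H(x+sv)$ is $D^2H(v)$, and it vanishes because $d\ge3$. \fine

\begin{thebibliography}{99}

\bibitem{AG} D.~H. Armitage and S.~J. Gardiner, \emph{Classical Potential Theory}, Springer, London, 2001.

\bibitem{ABR} S.~Axler, P.~Bourdon and W.~Ramey, \emph{Harmonic Function Theory}, 2nd ed., Graduate Texts in Mathematics 137, Springer, New York, 2001.

\bibitem{FS} C.~Fefferman and E.~M. Stein, \emph{$H^p$ spaces of several variables}, Acta Math. \textbf{129} (1972), 137--193.

\bibitem{GW} S.~Gleason and T.~Wolff, \emph{Lewy's harmonic gradient maps in higher dimensions}, Comm. Partial Differential Equations \textbf{16} (1991), 1925--1968.

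\bibitem{HN} P.~Hartman and L.~Nirenberg, \emph{On spherical image maps whose Jacobians do not change sign}, Amer. J. Math. \textbf{81} (1959), 901--920.

\bibitem{KZ} D.~Kalaj and J.-F. Zhu, \emph{A Lewy theorem for harmonic quasiregular mappings in three-space}, preprint, arXiv:2607.04720 (2026).

\bibitem{Le} H.~Lewy, \emph{On the non-vanishing of the Jacobian of a homeomorphism by harmonic gradients}, Ann. of Math. (2) \textbf{88} (1968), 518--529.

\bibitem{L3} \emph{A Liouville theorem for harmonic gradients in dimension three}, preprint, arXiv:2612.36527 (2026).

\bibitem{WY} M.~Warren and Y.~Yuan, \emph{Hessian estimates for the sigma-2 equation in dimension 3}, Comm. Pure Appl. Math. \textbf{62} (2009), 305--321.

\end{thebibliography}

\end{document}
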